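\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\Av}{\operatorname{Av}_R}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Nonlinear Landau damping for the non-relativistic Vlasov-Maxwell system in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the nonlinear asymptotic stability of a class of spatially homogeneous equilibria of the Vlasov-Maxwell system with Newtonian particle transport, posed in $\RR^3\times\RR^3$. The class consists of all smooth positive radial profiles with a $|v|^{-4}$ tail, and includes the Poisson equilibrium. The perturbations are small, localized and of finite regularity, and no symmetry is imposed on them. The solution is global, the electric and magnetic fields decay like $t^{-2+}$ and $t^{-4/3+}$, the energy of the field tends to zero, and the distribution function scatters to free transport.
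\end{abstract}

\tableofcontents

\section{Introduction}

We consider a collisionless plasma of electrons in a fixed uniform background of ions. The distribution of the electrons is written $\mu(v)+f(t,x,v)$, with $x,v\in\RR^3$, where $\mu$ is a radial equilibrium whose mass is the ion density. As $(v\times B)\cdot\nabla_v\mu=0$, the Vlasov-Maxwell system takes the form
\begin{equation}\label{VM}
\left\{\begin{aligned}
\partial_tf+v\cdot\nabla_xf+(E+v\times B)\cdot\nabla_vf&=-E\cdot\nabla_v\mu,\\
\partial_tB+\nabla_x\times E=0,\qquad \nabla_x\cdot E&=\rho[f],\\
-\partial_tE+\nabla_x\times B=j[f],\qquad \nabla_x\cdot B&=0,
\end{aligned}\right.
\end{equation}
with $\rho[f]=\int f\,dv$ and $j[f]=\int vf\,dv$. We have normalized the speed of light and the plasma frequency to $1$. This can be achieved by a rescaling that preserves the class of equilibria below.

For the Vlasov-Maxwell system with Newtonian transport, global weak solutions go back to \cite{DPL} and local smooth solutions to \cite{AU,Deg}. The question studied here is whether the field generated by a small disturbance of $\mu$ dies out. For the linearized equations, decay was established by Han-Kwan, Nguyen and Rousset \cite{HKNR4} for relativistic particles, and by Smith \cite{Sm} for Newtonian particles near the Poisson equilibrium. We treat the nonlinear system \eqref{VM}.

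\subsection{Main result}
Write $\jb{\cdot}=\sqrt{1+|\cdot|^2}$. We consider smooth radial equilibria with $\int\mu\,dv=1$ that satisfy the following assumptions.
\begin{itemize}
\item {\bf (H1)} $|\partial_v^\alpha\mu(v)|\le C_\alpha\jb v^{-4-|\alpha|}$ for all $\alpha\in\mathbb N^3$.
\item {\bf (H2)} $\mu(v)\ge c_0\jb v^{-4}$ for some $c_0>0$.
\end{itemize}
Neither monotonicity nor analyticity is required. The model case is the Poisson equilibrium $\mu_P=\pi^{-2}\jb v^{-4}$. Other examples are the profiles $(1-\theta)\mu_*+\theta\mu_P$, where $0<\theta<1$ and $\mu_*\ge0$ is any radial Schwartz function of unit mass. A Maxwellian with an arbitrarily dilute power-law tail is therefore allowed.

The initial data $(f^0,E^0,B^0)$ are assumed to satisfy
\begin{equation}\label{compat}
\nabla_x\cdot E^0=\rho[f^0],\qquad B^0=\nabla_x\times A^0 .
\end{equation}

\begin{theorem}\label{theo-main}
Let $\mu$ be as above and let $\delta>0$. There are $N_0\in\mathbb N$ and $\eps_*>0$ with the following property. If \eqref{compat} holds and
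\begin{equation}\label{data}
\eps_0:=\sum_{|\alpha|\le N_0}\Big(\big\|\jb x^4\jb v^8\partial_{x,v}^\alpha f^0\big\|_{L^\infty}+\big\|\jb x^{3+\min(|\alpha|,1)}\partial_x^\alpha(E^0,A^0)\big\|_{L^\infty}\Big)\le\eps_*,
\end{equation}
then \eqref{VM} has a global classical solution with these data. For $t\ge0$ and $n\in\{0,1\}$, it satisfies
\begin{equation}\label{decay}
\begin{gathered}
\|\nabla_x^nE(t)\|_{L^\infty}\lesssim\eps_0\jb t^{-2-\frac n3+\delta},\qquad
\|\nabla_x^nB(t)\|_{L^\infty}\lesssim\eps_0\jb t^{-\frac43-\frac n3+\delta},\\
\|E(t)\|_{L^2}+\|B(t)\|_{L^2}\lesssim\eps_0\jb t^{-\frac56+2\delta}.
\end{gathered}
\end{equation}
Moreover, there is $f_\infty\in L^2(\RR^6)$ such that
\begin{equation}\label{scat}
\|f(t,x+tv,v)-f_\infty(x,v)\|_{L^2_{x,v}}\lesssim\eps_0\jb t^{-1/5}.
\end{equation}
The solution is unique among classical solutions for which $(E,B)\in C(\RR_+;L^2)$, and $(E,B)$ and $\nabla_x(E,B)$ are bounded on bounded time intervals.
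\end{theorem}

The assumption on $E^0$ allows for the Coulomb field of any small neutral Schwartz charge distribution. To our knowledge, this is the first asymptotic stability theorem for a non-trivial homogeneous equilibrium of the collisionless Vlasov-Maxwell system in $\RR^3$, under general localized perturbations. The exponents for $B$ are those found in \cite{HKNR4,Sm} for the non-oscillatory part of the linearized field.

The theorem does not cover the relativistic system, nor equilibria with thin tails. The proof uses that every wave, including a light wave, is resonant with enough particles of the equilibrium. This relies on the heavy tail and on the fact that Newtonian speeds are unbounded. Relativistic plasmas carry undamped waves \cite{HKNR4}, which we do not treat.

\subsection{Structure of the field}
For $\mu=\mu_P$, the transverse modes $e^{\lambda t+ik\cdot x}$ solve $\lambda^2+|k|^2+\lambda/(\lambda+|k|)=0$. When $|k|\ll1$, the roots are close to $\pm i-|k|/2$ and to $-|k|^3$. When $|k|\gg1$, there are two light waves with $\Re\lambda\approx-1/(4|k|)$. Compared with the electrostatic problem, three difficulties arise.

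First, the root $-|k|^3$ produces a magnetic field of size $t^{-4/3}$ that is concentrated in $|x|\lesssim t^{1/3}$. The classical condition $\int t\|\nabla_x(E,B)\|_{L^\infty}dt<\infty$ for dispersion of the characteristics \cite{BD} is then out of reach. The force $v\times B$ is also unbounded in $v$. We show that the condition nevertheless holds \emph{along every trajectory}: slow particles hardly feel $B$, and the others cross the region of concentration quickly.

Second, the slow mode gains only $t^{-1/3}$ per derivative. The derivatives of the flow along the vector field $\nabla_v+t\nabla_x$ therefore cannot be expected to be uniformly close to those of the free flow. We estimate them on average, using that few trajectories meet the slow mode at two distant times.

Third, the response of a light wave to a current loses one derivative. The smoothing of \cite{GS1} is unavailable, because some particles travel at the speed of light. We prove that the nonlinear part of the current gains one derivative, with a constant that decays in time. Comparison with the flow of a mollified field then gives the high regularity, without tame estimates for the flow.

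\subsection{Landau damping and related stability results}
Nonlinear Landau damping was proved on the torus by Mouhot and Villani \cite{MV}. In $\RR^3$ with screened interactions, it was proved in \cite{BMM1} and then by a Lagrangian method in \cite{HKNR2}. Without screening, the linearized Vlasov-Poisson system is described in \cite{HKNR3,BMM2,IPWW2}. The nonlinear stability of the Poisson equilibrium is due to Ionescu, Pausader, Wang and Widmayer \cite{IPWW1}; see \cite{NWZ} for a shorter proof and \cite{IN} for two dimensions. Theorem \ref{theo-main} is an electromagnetic counterpart of \cite{IPWW1}. Nonlinear damping in the presence of undamped waves was obtained in \cite{Ng} for the Vlasov-Klein-Gordon system.

For the relativistic Vlasov-Maxwell system, the nonlinear asymptotics are well understood near vacuum \cite{GS2,WY,Big}. Near homogeneous equilibria on the torus, \cite{HKNR1} gives stability over long finite times in the non-relativistic regime.

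We borrow several ideas. The straightening of characteristics is that of \cite{HKNR2}. The nonlinear moments, and the use of their balance laws to handle plasma oscillations, follow \cite{NWZ,IN}. The scaling $|k|^3t$ was identified in \cite{HKNR4}. Our gain of one derivative is a large-time version, for the true flow, of an averaging estimate of Han-Kwan and Rousset \cite{HKR}. The comparison with mollified fields is in the spirit of \cite{BS}.

\subsection{Organization of the paper}
The proof has three parts.

\smallskip\noindent{\bf I.} In Section \ref{sec-FL} we write \eqref{VM} as a linear system forced by a nonlinear current, and we study its dispersion functions. Section \ref{sec-Green} bounds the Green functions and solves the forced problem.

\smallskip\noindent{\bf II.} Section \ref{sec-char} describes the characteristics of a given decaying field. Section \ref{sec-source} establishes the decay and the regularity of the nonlinear current.

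\smallskip\noindent{\bf III.} Section \ref{sec-proof} concludes with a fixed point argument. Two elementary lemmas are placed in the Appendix.

\smallskip
\noindent\emph{Notation.} We write $U=(E,B)$ and $\nabla=\nabla_x$ on fields. For times $t,s,\sigma\ge0$ and a velocity $v$, we set
$$T=1+t,\qquad S=1+s,\qquad \Sigma=1+\sigma,\qquad \tau=t-s,\qquad \nu=\jb v.$$
We may assume that $\delta$ is small, and we fix
$$p=1+\delta,\qquad a=\tfrac85,\qquad a'=a+\delta .$$
We write $\|\cdot\|_q$ for the $L^q_x$ norm and put $\|g\|_{L^\infty_b}=\|\jb x^bg\|_\infty$. In exponents, $C$ is an absolute constant; in particular it does not depend on $\delta$. Implicit constants may depend on $\mu$ and $\delta$.

Let $\chi$ be a smooth radial function, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. The multiplier $\chi(k/K)$ is denoted by $P_{\le K}$, and $P_K=P_{\le K}-P_{\le K/2}$ for $K\in2^{\mathbb Z}$.

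\section{Fourier-Laplace stability analysis}\label{sec-FL}

\subsection{Reformulation}
Given a field $U$, let $Z_{s,t}=(X_{s,t},V_{s,t})(x,v)$ solve
$$\partial_sX=V,\qquad \partial_sV=E(s,X)+V\times B(s,X),\qquad Z_{t,t}=(x,v).$$
This flow preserves Lebesgue measure. We abbreviate $Z_s=Z_{s,t}$. The Vlasov equation and its linear response are solved by
\begin{equation}\label{rep-f}
\begin{aligned}
f[U]&=f^0(Z_0)-\int_0^tE(s,X_s)\cdot\nabla\mu(V_s)\,ds,\\
f^{lin}[U]&=-\int_0^tE(s,x-\tau v)\cdot\nabla\mu(v)\,ds .
\end{aligned}
\end{equation}
For a monomial $\psi(v)$ of degree at most two, we define
$$\cM_\psi[U]=\int\psi\,(f-f^{lin})\,dv,\qquad \varrho=\cM_1,\qquad J=\cM_v .$$
These integrals converge for the fields that we shall use, see \eqref{crude-f}. The function $f-f^{lin}$ solves the free transport equation with source $-(E+v\times B)\cdot\nabla_vf$. Hence
\begin{equation}\label{balance}
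\partial_t\varrho+\nabla\cdot J=0,\qquad
\partial_tJ+\nabla\cdot\cM_{v\otimes v}=\int(E+v\times B)f\,dv,\qquad (\varrho,J)|_{t=0}=(\rho,j)[f^0].
\end{equation}
Set $\mathcal LE=j[f^{lin}]$, so that $\|\mathcal LE(t)\|_2\lesssim\int_0^t\|E\|_2\,ds$. The constraints in \eqref{VM} are propagated from $t=0$. Thus \eqref{VM} is equivalent to
\begin{equation}\label{forced}
\partial_tE=\nabla\times B-\mathcal LE-J,\qquad \partial_tB=-\nabla\times E,\qquad U|_{t=0}=(E^0,B^0),
\end{equation}
with $J=J[U]$.

In the rest of this section and in the next one, $(\varrho,J)$ is a \emph{given} pair, continuous and polynomially bounded in $L^2$, which satisfies the first and last relations in \eqref{balance}. Then \eqref{forced} has a unique solution in $C(\RR_+;L^2)$, and it grows at most exponentially.

\subsection{Resolvent equations}
Let $r=|k|$, and let $\Pi_\parallel,\Pi_\perp$ be the projections on $k$ and $k^\perp$. We introduce
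$$g_\perp(u)=\int_{\RR^2}\mu(u,v')\,dv',\qquad g_\parallel(u)=-ug_\perp'(u)=2\pi u^2\mu(u,0,0).$$
Both functions are even and of unit mass, and their $j$-th derivatives are $O(\jb u^{-2-j})$. By (H2),
$$g_\perp\simeq\jb u^{-2},\qquad g_\parallel\simeq u^2\jb u^{-4}.$$
For $*\in\{\perp,\parallel\}$ and $\Re\lambda>0$, put $\kappa_*=\int g_*(u)(\lambda+iru)^{-1}du$. The electric and magnetic dispersion functions are
$$D(\lambda,k)=1+\kappa_\parallel/\lambda,\qquad M(\lambda,k)=\lambda^2+r^2+\lambda\kappa_\perp .$$
A tilde denotes the Fourier-Laplace transform.

\begin{lemma}\label{lem-res}
Let $\cH=J-|\nabla|\nabla\Delta^{-1}\varrho$ and $\cS=(\partial_t+|\nabla|)\cH$. The solution of \eqref{forced} satisfies
\begin{equation}\label{resolvent}
\begin{aligned}
\widetilde E&=\widetilde G_E(\widehat E^0-\widetilde\cH)+\frac{r^2}M\Pi_\perp\widehat A^0,
&\widetilde G_E&=\frac\lambda M\Pi_\perp+\frac{\Pi_\parallel}{(\lambda+r)D},\\
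\widetilde B&=\widetilde G_B(\widehat E^0-\widetilde\cH)+\frac{\lambda+\kappa_\perp}M\,ik\times\widehat A^0,
&\widetilde G_B&=-\frac{ik\times{}}M,
\end{aligned}
\end{equation}
and $\widetilde\cH=(\lambda+r)^{-1}(\widehat\cH(0)+\widetilde\cS)$.
\end{lemma}

\begin{proof}
Integrating over the velocities orthogonal to $k$ gives $\widetilde{\mathcal LE}=(\kappa_\perp\Pi_\perp+\kappa_\parallel\Pi_\parallel)\widetilde E$. Elimination in \eqref{forced} then yields
$$M\Pi_\perp\widetilde E=\lambda\Pi_\perp(\widehat E^0-\widetilde J)+ik\times\widehat B^0,\qquad
M\widetilde B=(\lambda+\kappa_\perp)\widehat B^0-ik\times(\widehat E^0-\widetilde J).$$
In these two formulas $J$ can be replaced by $\cH$, since the difference is a gradient.

For the longitudinal part, we have $\lambda D\,\Pi_\parallel\widetilde E=\Pi_\parallel(\widehat E^0-\widetilde J)$. By \eqref{compat} and the continuity equation, the right-hand side is $\lambda$ times the transform of $\nabla\Delta^{-1}\varrho$. Hence
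$$(\lambda+r)\Pi_\parallel(\widehat E^0-\widetilde J)=\lambda\Pi_\parallel(\widehat E^0-\widetilde\cH),$$
and the lemma follows.
\end{proof}

\subsection{Spectral stability}
On the axis $\lambda=i\omega$, set $\zeta=\omega/r$. The boundary values of $M$ and $D$ are
\begin{equation}\label{axis}
M=r^2-\omega^2+m_\perp(\zeta),\qquad D=1-\frac{m_\parallel(\zeta)}{\omega^2}=1+\frac{n(\zeta)}{r^2},
\end{equation}
where
$$m_*(\zeta)=\zeta\int\frac{g_*(u)\,du}{\zeta+u-i0},\qquad n(\zeta)=-\int\frac{g_\perp'(u)\,du}{\zeta+u-i0}.$$
By Plemelj's formula and Lemma \ref{lem-Cauchy},
\begin{equation}\label{m-bounds}
\Im m_*=\pi\zeta g_*(\zeta),\qquad |\partial_\zeta^j(m_*-1)|\lesssim\jb\zeta^{-1-j},\qquad |\partial_\zeta^jn|\lesssim\jb\zeta^{-2-j}.
\end{equation}
In addition, $m_\perp(0)=0$ and $n(0)=2\pi\int\mu(u,0,0)\,du>0$.

\begin{proposition}\label{prop-stab}
For $k\ne0$, the functions $M$ and $D$ have no zero in $\{\Re\lambda\ge0\}$.
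\end{proposition}

\begin{proof}
If $\Re\lambda>0$, then $\Re\kappa_*>0$. Thus $M/\lambda=\lambda+r^2/\lambda+\kappa_\perp$ and $\lambda D=\lambda+\kappa_\parallel$ have positive real parts. If $\lambda=i\omega\ne0$, the imaginary parts of $M$ and $D$ are non-zero by \eqref{m-bounds}. Finally, $M(0,k)=r^2>0$ and $D(0,k)>1$.
\end{proof}

\subsection{The dispersion functions on the imaginary axis}
We distinguish three regions, with an associated frequency scale $d$:
$$\begin{array}{lll}
\text{I}:& r\le1,\ |\omega|\le\frac12,\quad& d=r^3+|\omega|;\\[2pt]
\text{II}:& r\le1,\ |\omega|>\frac12,& d=r+\big||\omega|-1\big|;\\[2pt]
\text{III}:& r>1,& d=r^{-1}+\big||\omega|-r\big|.
\end{array}$$
The definitions agree up to constants near the interfaces, and $d\lesssim r+|\omega|$ everywhere. We write $b\in\mathrm S(\mathfrak m)$ if, for all $j$ and $\alpha$,
$$|\partial_\omega^j\partial_k^\alpha b|\lesssim\mathfrak m\,d^{-j}\max(r,r^{-1})^{|\alpha|}.$$

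\begin{lemma}\label{lem-symb}
In region {\rm I}, $M^{-1}\in\mathrm S((r+|\omega|)/d)$ and $D^{-1}\in\mathrm S((r+|\omega|)^2)$. In regions {\rm II} and {\rm III}, $M^{-1}\in\mathrm S(d^{-1}(r+|\omega|)^{-1})$ and $D^{-1}\in\mathrm S((r+|\omega|)/d)$.
\end{lemma}

\begin{proof}
We begin with the lower bounds on $|M|$ and $|D|$. When $r$ stays in a compact subset of $(0,\infty)$, they follow from Proposition \ref{prop-stab} and the behavior as $\omega\to\infty$. We may thus assume that $r$ is small or large.

In region I, if $|\zeta|$ is large, then $|m_*-1|\le1/4$. Hence $|M|\gtrsim1$ and $|D|\gtrsim\omega^{-2}$. If $|\zeta|$ is bounded, then $|\Im M|\simeq|\zeta|$ and $\Re M=r^2+O(|\zeta|)$, so that $|M|\gtrsim r^2+|\zeta|=d/r$. In this case we also have $|n|\gtrsim1$, whence $|D|\gtrsim r^{-2}$.

In region II, both $M$ and $-\omega^2D$ have an imaginary part of size $r/|\omega|$ and a real part equal to $1-\omega^2+O(r)$. Their moduli are therefore $\gtrsim d|\omega|$.

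In region III, we have $|D|\simeq1$. If $|r^2-\omega^2|$ is large, it is comparable to $|M|$. Otherwise $|\zeta|\simeq1$ and $|\Im M|\gtrsim1$. Thus $|M|\gtrsim1+|r^2-\omega^2|\gtrsim d(r+|\omega|)$.

We turn to the derivatives. By \eqref{m-bounds},
$$|\partial_\omega^j(r\partial_r)^l\,m_*(\omega/r)|\lesssim\frac{r}{(r+|\omega|)^{1+j}}\quad(j+l\ge1),\qquad
|\partial_\omega^j(r\partial_r)^l\,[r^{-2}n(\omega/r)]|\lesssim\frac1{(r+|\omega|)^{2+j}}.$$
For $j=0$ and $l\ge1$ we also have $|(r\partial_r)^lm_\perp(\omega/r)|\lesssim|\zeta|\jb\zeta^{-2}\lesssim|M|$. Comparing with the lower bounds, we find $M\in\mathrm S(|M|)$ and $D\in\mathrm S(|D|)$. Here we use the first expression of $D$ in \eqref{axis} in region II, and the second one elsewhere. The lemma follows from the chain rule.
\end{proof}

\section{Green functions and the forced problem}\label{sec-Green}

\subsection{Electric and magnetic Green functions}
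We call \emph{electric symbols} the three multipliers $\widetilde G_E$, $\widetilde G_E/(\lambda+r)$ and $r^2M^{-1}\Pi_\perp$. The \emph{magnetic symbols} are $\widetilde G_B$, $\widetilde G_B/(\lambda+r)$ and $(\lambda+\kappa_\perp)M^{-1}ik\times{}$.

For fixed $k\neq0$, they are holomorphic in $\Re\lambda>0$, continuous up to the axis, and $O(1/|\lambda|)$ at infinity. Their inverse Laplace transforms can therefore be computed on the axis.

\begin{proposition}\label{prop-Green}
Let $G(t,x)$ be the kernel of one of these six symbols. For $K<1$,
\begin{equation}\label{G-low}
|P_KG(t,x)|\lesssim\log(2/K)\,h(t)\,K^3\jb{Kx}^{-4},
\end{equation}
where $h=h_E$ for an electric symbol, $h=h_B$ for a magnetic symbol, and
$$h_E(t)=\jb{Kt}^{-4}+\jb t^{-1}\jb{K^3t}^{-4},\qquad h_B(t)=K\jb{K^3t}^{-4}.$$
For $K\ge1$,
\begin{equation}\label{G-high}
|P_KG(t,x)|\lesssim K^C\jb t^{-4}\jb x^{-4}.
\end{equation}
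Finally, for $|k|\ge1/2$,
\begin{equation}\label{G-L2}
|\widehat G(t,k)|\lesssim r\log(2+r),\qquad |\widehat G_E(t,k)|+|\widehat G_B(t,k)|\lesssim\log(2+r)\,\jb{t/r}^{-4}.
\end{equation}
\end{proposition}

\begin{proof}
We have $\kappa_\perp=(ir)^{-1}m_\perp(\zeta)/\zeta\in\mathrm S((r+|\omega|)^{-1})$, and $\lambda\in\mathrm S(d)$ in region I. Lemma \ref{lem-symb} then gives the following classes.
\begin{itemize}
\item The electric symbols are in $\mathrm S(1)$ in region I and in $\mathrm S(1/d)$ in region II.
\item The magnetic symbols are in $\mathrm S(r/d)$ in regions I and II.
\item In region III, all six are in $\mathrm S(r/d)$, while $\widetilde G_E,\widetilde G_B\in\mathrm S(1/d)$.
\end{itemize}

Fix $r\simeq K$ and decompose the range $|\omega|\lesssim\jb K$ smoothly into pieces on which $d\simeq2^i$. There are $O(\log(K+2/K))$ pieces. The smallest value of $2^i$ is comparable to $K^3$, $K$ and $1/K$ in regions I, II and III. After integration by parts in $\omega$, a piece of class $\mathrm S(\mathfrak m)$ contributes $O(\mathfrak m2^i\jb{2^it}^{-6})$ to $\widehat G(t,k)$. For the electric symbols in region I, we use
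$$\sum_{K^3\lesssim2^i\lesssim1}2^i\jb{2^it}^{-6}\lesssim\jb t^{-1}\jb{K^3t}^{-4}.$$

In the remaining range $|\omega|\gg\jb K$, a symbol of class $\mathrm S(\mathfrak m)$ equals $c(k)/\lambda$ plus a term of class $\mathrm S(\mathfrak m\jb r/|\omega|)$. The inverse Fourier transform of $(1-\chi(\omega))/\omega$ is bounded and rapidly decreasing. Hence this range contributes no more than a piece with $2^i\simeq\jb K$.

Summation proves \eqref{G-L2}. Each derivative in $k$ costs a factor $\max(K,1/K)$. Four integrations by parts in $k$ then give \eqref{G-low} and \eqref{G-high}.
\end{proof}

\subsection{Bounds on the field}
Let $\|g\|_Y=\|g\|_p+\|g\|_{L^\infty_a}$.

\begin{defi}
A field $U\in C(\RR_+;H^4)$ is \emph{$\eps$-admissible} if, for $n\in\{0,1,2\}$ and $\bar n=\min(n,1)$,
\begin{equation}\label{adm}
\begin{aligned}
\|\nabla^nE(t)\|_Y&\le\eps T^{-\bar n+\delta},&\qquad \|\nabla^nE(t)\|_\infty&\le\eps T^{-2-\bar n/3+\delta},\\
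\|\nabla^nB(t)\|_Y&\le\eps T^{-(1+\bar n)/3+\delta},& \|\nabla^nB(t)\|_\infty&\le\eps T^{-(4+\bar n)/3+\delta}.
\end{aligned}
\end{equation}
\end{defi}

We fix an integer $N\ge C/\delta$, with $C$ as required in the next proof, and we set $N_0=40(N+1)^2$.

\begin{proposition}\label{prop-lin}
Let $\eps_1\ge\eps_0$. Assume that, for all $t\ge0$ and $K\ge1$,
\begin{gather}
\|\nabla_{t,x}(\varrho,J)\|_{L^1\cap L^\infty_{a'}}\le\eps_1T^{-1},\qquad \|\nabla_{t,x}(\varrho,J)\|_\infty\le\eps_1T^{-5/2},\label{S1}\\
\|P_K(\varrho,J)\|_2\le\eps_1K^{-N-15/16}\,T^{15/8}.\label{S2}
\end{gather}
Then the solution of \eqref{forced} is $O(\eps_1)$-admissible, and $\|U(t)\|_{H^N}\lesssim\eps_1T^2$.
\end{proposition}

\begin{proof}
In this proof $\|\cdot\|$ is the norm of $L^1\cap L^\infty_{a'}$. By Lemma \ref{lem-conv}, $P_K\cS$ satisfies the bounds \eqref{S1}, up to a constant. The same lemma gives
$$\|P_K(E^0,A^0,\cH(0))\|\lesssim\eps_0\log(2+1/K).$$
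By Lemma \ref{lem-res}, $U$ is a sum of Green functions applied to these data and of space-time convolutions of Green functions with $\cS$.

\smallskip\noindent\emph{Low frequencies.} Let $K<1$ and $L=\log(2T/K)$. We split the time convolution at $t/2$ and use \eqref{G-low}, Lemma \ref{lem-conv} and Bernstein's inequality. This gives
\begin{align*}
\|P_KE\|&\lesssim\eps_1L^2\Big[h_E(t/2)+T^{-1}\int_0^th_E\Big],\\
\|P_KE\|_\infty&\lesssim\eps_1L^2\Big[K^3h_E(t/2)+\min(T^{-5/2},K^3T^{-1})\int_0^th_E\Big],
\end{align*}
and the same bounds for $B$ with $h_B$. Now $\int_0^th_E\lesssim L\min(T,K^{-1})$ and $\int_0^th_B\lesssim K\min(T,K^{-3})$. Therefore
$$\begin{aligned}
\|P_KE\|&\lesssim\eps_1L^3\jb{KT}^{-1},&\quad \|P_KE\|_\infty&\lesssim\eps_1L^3\min(T^{-2},K^{-1}T^{-7/3}),\\
\|P_KB\|&\lesssim\eps_1L^3K\jb{K^3T}^{-1},& \|P_KB\|_\infty&\lesssim\eps_1L^3\min(T^{-4/3},K^{-1}T^{-5/3}).
\end{aligned}$$
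Each derivative in $x$ adds a factor $K$. These are the rates in \eqref{adm}, with $L^3$ in place of $T^\delta$.

To sum over $K$, note that $\|P_Kg\|_\infty\lesssim K^3\|P_Kg\|$. By interpolation, $\|P_Kg\|_Y\lesssim K^\delta\|P_Kg\|$, which makes the $Y$ norms summable. For the $L^\infty$ norms, we use the factor $K^3$ when $K\le1/T$. Only $O(\log 2T)$ values of $K$ remain.

\smallskip\noindent\emph{High frequencies.} Let $K\ge1$. We use \eqref{resolvent} with the source $\cH$, together with \eqref{G-L2} and \eqref{S2}. Since $\int_0^t\jb{\tau/K}^{-4}ds\lesssim K^{7/8}T^{1/8}$, we obtain
\begin{equation}\label{high-L2}
\|P_KU(t)\|_2\lesssim\eps_1\log(2K)\,K^{-N-1/16}\,T^2 .
\end{equation}
With the low-frequency bounds, this proves the $H^N$ estimate. It also gives the continuity in $H^4$.

Next, using the source $\cS$ and \eqref{G-high}, we find
$$\|P_KU\|\lesssim\eps_1K^CT^{-1},\qquad \|P_KU\|_\infty\lesssim\eps_1K^CT^{-5/2}.$$
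By \eqref{high-L2}, we also have $\|P_KU\|_\infty\lesssim\eps_1K^{2-N}T^2$. The geometric mean of the last two bounds, with weights $29/30$ and $1/30$, gives
$$\|P_KU\|_\infty\lesssim\eps_1K^{C-N/30}T^{-7/3}.$$
Interpolating with the bound on $\|P_KU\|$, we get $\|P_KU\|_Y\lesssim\eps_1K^{C-\delta N/60}T^{-1}$. For $N\ge C/\delta$, these bounds are summable against $K^2$ and imply \eqref{adm}.
\end{proof}

\section{Characteristics}\label{sec-char}

In this section and the next, $U$ is an $\eps$-admissible field, with $\eps$ small and $\eps_0\lesssim\eps$. It need not solve Maxwell's equations. Interpolation and the Sobolev inequality give, for $q\ge p$,
\begin{equation}\label{Lq}
\|\nabla E\|_q+T^{-1}\|E\|_q\lesssim\eps T^{-\frac73+\frac4{3q}+C\delta},\qquad \|E\|_2\lesssim\|\nabla E\|_{6/5}\lesssim\eps T^{-\frac{11}9+C\delta}.
\end{equation}
Inside an integral in $\sigma$, fields are evaluated at $(\sigma,X_\sigma)$ unless otherwise indicated. For $n\ge1$ we set
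$$\fa_n(\sigma)=|\nabla^nE|+|V_\sigma||\nabla^nB| .$$

\subsection{The force along a trajectory}

\begin{lemma}\label{lem-line}
Along every characteristic, $|V_\sigma-v|\lesssim\eps\nu$ for all $\sigma\ge0$, and
\begin{equation}\label{line}
\int_0^\infty\big(\Sigma\fa_1+\Sigma\fa_2+|U|+|\nabla U|\big)\,d\sigma\lesssim\eps .
\end{equation}
\end{lemma}

\begin{proof}
We have $|\partial_\sigma V|\lesssim\jb V|U|$ and $\int\|U\|_\infty d\sigma\lesssim\eps$. This gives the first claim. In \eqref{line}, only the terms $\Sigma|V||\nabla^nB|$ do not follow from the $L^\infty$ bounds in \eqref{adm}.

Consider the interval $I=[s,2s+1]$, on which $|V_\sigma-V_s|\lesssim\eps(|V_s|+S^{-1+\delta})$. If $|V_s|\le S^{-1/2}$, then
$$\int_I|V||\nabla^nB|\,d\sigma\lesssim\eps S^{-\frac12+1-\frac53+\delta}=\eps S^{-\frac76+\delta}.$$
Otherwise, $y=X_\sigma\cdot V_s/|V_s|$ satisfies $\partial_\sigma y\gtrsim|V_\sigma|$ on $I$. We take $y$ as the variable of integration and get
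$$\int_I|V||\nabla^nB|\,d\sigma\lesssim\eps S^\delta\int_\RR\min\big(S^{-\frac53},S^{-\frac23}|y|^{-\frac85}\big)\,dy\lesssim\eps S^{-\frac{25}{24}+\delta}.$$
Both bounds remain summable over dyadic $S$ after multiplication by $S$.
\end{proof}

In particular, $\jb{V_\sigma}\simeq\nu$, and for a suitable constant $C_0$,
\begin{equation}\label{exterior}
|x|\ge C_0\nu T\quad\Longrightarrow\quad|X_\sigma|\ge|x|/2\quad\text{for all }0\le\sigma\le t .
\end{equation}

\subsection{Derivatives of the flow}
The derivatives of $X$ solve equations of the form
\begin{equation}\label{Jacobi}
\ddot\xi=(\xi\cdot\nabla)E+V\times(\xi\cdot\nabla)B+\dot\xi\times B+h .
\end{equation}

\begin{lemma}\label{lem-flow}
For all $s,t\ge0$, we have $|\nabla_vX_{s,t}+\tau I|\lesssim\eps|\tau|$. For $s\le t$, the following holds.
\begin{enumerate}
\item If $\xi$ solves \eqref{Jacobi} with $\xi(t)=\dot\xi(t)=0$, then
\begin{equation}\label{Duhamel}
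|\xi(s)|\lesssim\int_s^t(\sigma-s)|h|\,d\sigma,\qquad |\dot\xi(s)|\lesssim\int_s^t\frac\Sigma S|h|\,d\sigma .
\end{equation}
\item We have
\begin{equation}\label{flow-bounds}
\begin{gathered}
|\nabla_xX_s|+S|\nabla_xV_s|\lesssim1,\qquad |\nabla_vV_s|+|\nabla_x\nabla_vV_s|\lesssim T/S,\\
|\nabla_x\nabla_vX_s|\lesssim\tau,\qquad |\nabla_v^2X_s|\lesssim\tau^2,\qquad |\nabla_v^2V_s|\lesssim\tau T/S .
\end{gathered}
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We shall repeatedly use the inequality
\begin{equation}\label{elem}
(\sigma-s)\,T/\Sigma\le\tau\qquad(s\le\sigma\le t).
\end{equation}
Let $\xi$ solve \eqref{Jacobi} with $h=0$, $\xi(t)=0$ and $|\dot\xi(t)|=1$. Let $\Lambda$ be the supremum over $s<t$ of $|\xi(s)|/\tau+S|\dot\xi(s)|/T$. Integrating once and twice, and using \eqref{elem} and \eqref{line}, we obtain
$$\frac ST|\dot\xi(s)-\dot\xi(t)|+\frac{|\xi(s)+\tau\dot\xi(t)|}\tau\lesssim\Lambda\int_s^t(\Sigma\fa_1+|B|)\,d\sigma\lesssim\eps\Lambda .$$
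Hence $\Lambda\lesssim1$, which gives the bounds on $\nabla_vZ_s$ for $s\le t$. For $s>t$ we argue in the same way with $\Lambda=\sup|\dot\xi|$.

The propagator in Duhamel's formula for \eqref{Jacobi} is $\nabla_vZ_{s,\sigma}$, so \eqref{Duhamel} follows. We apply it to $\nabla_xX-I$, to $\nabla_x\nabla_vX$ and to $\nabla_v^2X$. The respective sources are bounded by constant multiples of
$$\fa_1,\qquad (t-\sigma)\fa_2+\frac T\Sigma|\nabla B|,\qquad (t-\sigma)^2\fa_2+(t-\sigma)\frac T\Sigma|\nabla B| .$$
With \eqref{line} and \eqref{elem}, this proves \eqref{flow-bounds}.
\end{proof}

We now straighten the characteristics. For $s<t$, set
$$w=\frac{x-X_s}\tau=\frac1\tau\int_s^tV_\sigma\,d\sigma,\qquad \Theta=\nabla_vw,\qquad \beta=\int_s^t\big[(\sigma-s)\fa_1+|U|\big]\,d\sigma\lesssim\eps .$$
Since $|\Theta-I|\le1/2$, the map $v\mapsto w$ is a diffeomorphism of $\RR^3$. The function $\nabla_vX_\sigma+(t-\sigma)I$ solves \eqref{Jacobi} with $|h|\lesssim(t-\sigma)\fa_1+|B|$. From \eqref{Duhamel} and the source of $\nabla_v^2X$ given above, we get
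\begin{align}
|\Theta-I|+\frac{|v-w|+|V_s-w|}\nu&\lesssim\beta,\qquad\quad |\nabla_vV_s-I|\lesssim\frac TS\int_s^t\big[\tau\fa_1+|B|\big]d\sigma,\label{Theta}\\
|\nabla_v\Theta|&\lesssim\int_s^t\big[(t-\sigma)\min(t-\sigma,\sigma-s)\fa_2+\tau|\nabla B|\big]d\sigma\lesssim\eps\tau .\label{dTheta}
\end{align}
Next, let $\Gamma=\nabla_v+T\nabla_x$. The function $\Gamma X_\sigma-\Sigma I$ vanishes with its derivative at $\sigma=t$, and it solves \eqref{Jacobi} with $|h|\lesssim\Sigma\fa_1+|B|$. Thus
\begin{equation}\label{Gamma}
|\Gamma X_s-SI|\lesssim\int_s^t(\sigma-s)\big[\Sigma\fa_1+|B|\big]d\sigma,\qquad
|\Gamma V_s-I|\lesssim\int_s^t\frac\Sigma S\big[\Sigma\fa_1+|B|\big]d\sigma .
\end{equation}

For $|v|\ge1$, the direction of $V_\sigma$ is nearly constant, so $\int_0^t\jb{X_s}^{-a}ds\lesssim1/\nu$. Together with \eqref{rep-f} and \eqref{flow-bounds}, this gives
\begin{equation}\label{crude-f}
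|f|+|\nabla_{x,v}f|+|f^{lin}|+|\nabla_{x,v}f^{lin}|\le C(t)\,\nu^{-6},
\end{equation}
with $C(t)$ locally bounded. This justifies \eqref{balance} and the integrations by parts in $v$ below.

\subsection{Dispersion}
For dyadic $R\ge1$, let $\Av$ denote $R^{-3}$ times the integral over a ball $\{|v|\lesssim R\}$. The implicit constant may change from line to line. By Lemma \ref{lem-line}, the velocity may then be measured at any time along the trajectory. For $F\ge0$ we have $\int\nu^{-3}F\,dv\lesssim\sum_R\Av F$.

By Lemma \ref{lem-flow}, $v\mapsto X_{s,t}$ is a diffeomorphism with Jacobian $\simeq|t-s|^3$. Hence, for all $s\ne t$ and $1\le q\le\infty$,
\begin{equation}\label{one-point}
\Av|g(X_{s,t})|\lesssim(R|t-s|)^{-3/q}\|g\|_q .
\end{equation}
Since the flow preserves measure, the operator $g\mapsto\Av g(X_{\sigma,s})$ is also bounded on $L^1$, uniformly in $R$. Interpolation and the change of variables $(x,v)\mapsto Z_{s,t}$ give, for $1/q_1+1/q_2\ge1$,
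\begin{equation}\label{two-point}
\int\Av|g_1(X_{s,t})g_2(X_{\sigma,t})|\,dx\lesssim(R|\sigma-s|)^{3-\frac3{q_1}-\frac3{q_2}}\|g_1\|_{q_1}\|g_2\|_{q_2}.
\end{equation}
Distinguishing whether $|X_0|\ge|x|/2$ or not, and using \eqref{exterior}, we also obtain
\begin{equation}\label{data-disp}
\int\nu^{-4}\jb{X_{0,t}}^{-4}dv\lesssim T(T+|x|)^{-4}.
\end{equation}

\begin{lemma}\label{lem-av}
Let $\alpha,\theta\in[0,1]$. Assume that $\|g(\sigma)\|_p\le\Sigma^{-\alpha+\delta}$ and $\|g(\sigma)\|_\infty\le\Sigma^{-\alpha-3\theta+\delta}$. Then, for $0\le t_0\le t$, $j\in\{0,1,2\}$ and all $x$,
$$\int_{\RR^3}\int_0^t\nu^{-3}\jb{\sigma-t_0}^j\,|g(\sigma,X_{\sigma,t_0}(x,v))|\,d\sigma\,dv\lesssim T^{C\delta}(1+t_0)^{-\alpha-(2-j)\theta}.$$
\end{lemma}

\begin{proof}
Let $T_0=1+t_0$ and $\ell=R|\sigma-t_0|$. By \eqref{one-point},
$$\Av|g|\lesssim(RT)^{C\delta}\,\Sigma^{-\alpha}\min(\Sigma^{-3\theta},\ell^{-3}).$$
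We omit the factors $(RT)^{C\delta}$ and the logarithms. The range $T_0/2\le\Sigma\le2T_0$ contributes
$$R^{-1}T_0^{-\alpha}\int\jb\ell^j\min(T_0^{-3\theta},\ell^{-3})\,d\ell\lesssim R^{-1}T_0^{-\alpha-(2-j)\theta}.$$
In the remaining range, $\ell\simeq R\max(\Sigma,T_0)$ and the contribution is $R^{-3}T_0^{j-2-\alpha}$, which is smaller. We conclude by summing over $R$.
\end{proof}

By \eqref{adm}, the lemma applies, up to a factor $O(\eps)$, to the following functions and pairs $(\alpha,\theta)$:
\begin{equation}\label{pairs}
|\nabla U|+|\nabla^2U|:\ (\tfrac23,\tfrac13),\qquad |\nabla E|+|\nabla^2E|:\ (1,\tfrac49),\qquad \frac{|E|}\Sigma:\ (1,\tfrac23),\qquad |E|:\ (0,\tfrac23).
\end{equation}

\section{The nonlinear sources}\label{sec-source}

\subsection{Decay}

\begin{proposition}\label{prop-decay}
The pair $(\varrho,J)[U]$ satisfies \eqref{S1} with $\eps_1=O(\eps_0+\eps^2)$.
\end{proposition}

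\begin{proof}
We first prove these bounds for $\nabla\cM_\psi$, where $\deg\psi\le2$. Integration by parts in $v$ gives
$$T\partial_{x_i}\cM_\psi=\int(\psi\Gamma_i+\partial_i\psi)(f-f^{lin})\,dv .$$
We insert \eqref{rep-f}. In the contribution of $f^{lin}$ at time $s$, we call the velocity variable $w$ and substitute $w=(x-X_s)/\tau$. The electric field is then evaluated at $(s,X_s)$ in both contributions. Apart from the term containing $f^0$, the integrand in $(s,v)$ is, up to a sign,
\begin{align*}
&\psi(v)\,(\Gamma_iX_s\cdot\nabla)E\cdot\nabla\mu(V_s)-S\psi(w)\,\partial_iE\cdot\nabla\mu(w)\det\Theta\\
&\quad+E\cdot\Big[\psi(v)\nabla^2\mu(V_s)\Gamma_iV_s+\partial_i\psi(v)\nabla\mu(V_s)-\partial_i(\psi\nabla\mu)(w)\det\Theta\Big].
\end{align*}
By (H1) and \eqref{Theta}, it is bounded by a constant times
$$\nu^{-3}|\nabla E|\,\big(|\Gamma X_s-SI|+S\beta\big)+\nu^{-4}|E|\,\big(|\Gamma V_s-I|+\beta\big).$$
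Set $\se=|\nabla E|+|E|/S$ at time $s$. Using \eqref{Gamma} and $\fa_1\lesssim\nu|\nabla U|$, we arrive at
\begin{equation}\label{master}
T|\nabla\cM_\psi|\lesssim I_0+\sum_RI_R,\qquad I_R=\int_0^t\int_s^t\Av\cQ\,d\sigma\,ds,
\end{equation}
where
\begin{align*}
\cQ&=\Sigma\,\se(s,X_s)\big[R(\sigma-s)|\nabla U|+|U|\big](\sigma,X_\sigma)+\frac{\Sigma^2}S\,|E|(s,X_s)\,|\nabla U|(\sigma,X_\sigma),\\
I_0&=\eps_0\int\nu^{-5}\jb{X_0}^{-4}\Big(1+\int_0^t\big[\Sigma^2|\nabla U|+\Sigma|U|\big]d\sigma\Big)dv .
\end{align*}
We put $\gamma=3/p-1$, which is slightly less than $2$. The Sobolev exponent of $p$ is $p^*=3/\gamma$.

\smallskip\noindent\emph{Step 1: the $L^1$ norm.}
Suppose first that $\Sigma\ge2S$. Then $\sigma-s\simeq\Sigma$ and $\cQ\lesssim R\Sigma^2\,\se\,(|\nabla U|+|U|/\Sigma)$. By \eqref{two-point} with $q_1=q_2=p$,
$$\int\Av\cQ\,dx\lesssim\eps^2R^{-1}S^{-1+\delta}\Sigma^{-\frac53+C\delta}.$$
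This is integrable over $\{\Sigma\ge2S\}$.

Suppose next that $\Sigma\le2S$. We apply \eqref{two-point} to the three terms of $\cQ$, with $(q_1,q_2)=(\frac32,p)$, $(\frac32,p^*)$ and $(3,p)$. We have $\|U\|_{p^*}\lesssim\|\nabla U\|_p$ and $\|E\|_3\lesssim\|\se\|_{3/2}$. The three terms thus obey the same bound, and by \eqref{Lq},
$$\int\Av\cQ\,dx\lesssim S\,(R(\sigma-s))^{1-\gamma}\|\se(s)\|_{3/2}\|\nabla U(\sigma)\|_p\lesssim\eps^2(R(\sigma-s))^{1-\gamma}S^{1-\frac{13}9-\frac23+C\delta}.$$
The integral in $\sigma$ is $O(\eps^2R^{-1/2}S^{-10/9+C\delta})$, which is integrable in $s$. Hence $\sum_R\|I_R\|_1\lesssim\eps^2$.

For $I_0$, we use the $L^\infty$ bounds when $\sigma\le1$, and \eqref{two-point} with $(q_1,q_2)=(1,p)$ when $\sigma\ge1$. Since $\Sigma^{-3/p+4/3+\delta}$ is integrable, $\|I_0\|_1\lesssim\eps_0$.

\smallskip\noindent\emph{Step 2: the $L^\infty$ norm.}
We bound the factors at time $\sigma$ by
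\begin{equation}\label{second}
|\nabla U|\lesssim\eps\Sigma^{-\frac53+\delta},\qquad |U|\lesssim\eps\Sigma^{-\frac43+\delta},
\end{equation}
and we apply \eqref{one-point} to the factors at time $s$.

If $S\le T/2$, then $\int_s^t\cQ\,d\sigma\lesssim\eps RT^{4/3+\delta}\se$ and $\Av\se\lesssim\eps(RT)^{-3/p}S^{-1+\delta}$. If $S\ge T/2$, then
\begin{align*}
\int_s^t\Av\cQ\,d\sigma&\lesssim\eps T^\delta\Av\big[R\tau^2T^{-\frac23}\se+\tau T^{-\frac13}\se+\tau T^{-\frac23}|E|\big]\\
&\lesssim\eps T^\delta R^{-\gamma}\tau^{1-\gamma}\big[T^{-\frac23}\|\se\|_p+T^{-\frac13}\|\se\|_{p^*}+T^{-\frac23}\|E\|_{p^*}\big].
\end{align*}
The last bracket is $O(\eps T^{-5/3+C\delta})$, by \eqref{Lq} and $\|E\|_{p^*}\lesssim\|\nabla E\|_p$. Integrating in $s$ over both ranges, we get
\begin{equation}\label{IR}
I_R\lesssim\eps^2R^{-\gamma}T^{-\frac53+C\delta}.
\end{equation}
By \eqref{second} and \eqref{data-disp}, we also have $I_0\lesssim\eps_0T^{7/3+\delta}(T+|x|)^{-4}$. Therefore $\|\nabla\cM_\psi\|_\infty\lesssim(\eps_0+\eps^2)T^{-8/3+C\delta}$.

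\smallskip\noindent\emph{Step 3: the weighted norm.}
Recall that $a'=8/5+\delta$. The last bound on $I_0$ gives $\jb x^{a'}I_0\lesssim\eps_0$. If $|x|\lesssim RT$, then \eqref{IR} gives $\jb x^{a'}I_R\lesssim\eps^2R^{-1/3}$.

If $|x|\gg RT$, the whole trajectory lies in $\{|X|\ge|x|/2\}$, by \eqref{exterior}. The weighted bounds in \eqref{adm} then allow us to multiply the right-hand sides of \eqref{second} by $T^{4/3}|x|^{-a}$. Step 2 now gives
$$I_R\lesssim\eps^2R^{-\gamma}T^{-\frac13+C\delta}|x|^{-a}.$$
Using the weighted bounds on both factors of $\cQ$, we also have $I_R\lesssim\eps^2RT^5|x|^{-2a}$. The geometric mean with weights $1-\delta$ and $\delta$ yields $I_R\lesssim\eps^2R^{-1}|x|^{-a'}$. Summing over $R$ completes the estimates of $\nabla\cM_\psi$.

\smallskip\noindent\emph{Step 4: time derivatives.}
In view of \eqref{balance}, it remains to bound $|U|\bar\rho$, where $\bar\rho=\int\nu|f|\,dv$. By \eqref{rep-f}, \eqref{data-disp} and Lemma \ref{lem-av} with $j=0$, we have $\bar\rho\lesssim\eps T^{-4/3+C\delta}$. Splitting the velocities according to \eqref{exterior} gives $\bar\rho\lesssim\eps T^2\jb x^{-1}$. A geometric mean of these two bounds is
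$$\bar\rho\lesssim\eps T^{-\frac43+C\delta}\jb x^{-4\delta}.$$
The function $\jb x^{-4\delta}$ belongs to the dual of $L^p$. Hence $|U|\bar\rho$ is $O(\eps^2T^{-4/3+C\delta})$ in $L^1\cap L^\infty_{a'}$, and $O(\eps^2T^{-8/3+C\delta})$ in $L^\infty$. The proof is complete.
\end{proof}

\subsection{Gain of one derivative}

\begin{proposition}\label{prop-gain}
Let $U$ and $U+W$ be $\eps$-admissible. Assume that $\widehat W$ is supported in $\{|k|\ge K_0\}$, with $K_0\ge1$. Then, for $\deg\psi\le1$,
$$\|\cM_\psi[U+W](t)-\cM_\psi[U](t)\|_2\lesssim\eps\,\frac{\log(2K_0T)}{K_0}\,T^{-1/7}\sup_{s\le t}\frac{T^2}{S^2}\|W(s)\|_2 .$$
\end{proposition}

\begin{proof}
Write $W=(W_E,W_B)$. For $0\le\vartheta\le1$, the field $U+\vartheta W$ is $\eps$-admissible. In this proof, $Z$, $f$, $E$, $B$ and $U$ refer to this field. The function $\partial_\vartheta f$ vanishes at $t=0$. It is transported by the flow, with the source
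$$-W_E\cdot\nabla\mu-(W_E+v\times W_B)\cdot\nabla_vf .$$
Straightening the contribution of $f^{lin}$ as before, we obtain
$$\partial_\vartheta\cM_\psi=-\int_0^t\int W(s,X_s)\cdot(b_1+b_2)\,dv\,ds,$$
where
\begin{align*}
W\cdot b_1&=W_E\cdot\big[\psi(v)\nabla\mu(V_s)-\psi(w)\nabla\mu(w)\det\Theta\big],\\
W\cdot b_2&=\psi(v)\,(W_E+V_s\times W_B)\cdot(\nabla_vf)(s,Z_s).
\end{align*}

Componentwise, $W=\nabla\cdot W'$ with $W'=\nabla\Delta^{-1}W$ and $\|W'\|_2\le K_0^{-1}\|W\|_2$. Moreover,
$$(\nabla W')(s,X_s)=-\tau^{-1}\nabla_v[W'(s,X_s)]\,\Theta^{-1}.$$
We integrate by parts in $v$ when $\tau\ge1/K_0$. Set $b_i^\sharp=(1+|\nabla_v\Theta|)|b_i|+|\nabla_vb_i|$ and $b^\sharp=b_1^\sharp+b_2^\sharp$. By the Cauchy-Schwarz inequality and the preservation of measure,
\begin{equation}\label{Schur}
\|\partial_\vartheta\cM_\psi\|_2\lesssim\int_0^t\min\Big(1,\frac1{K_0\tau}\Big)(\mathcal B_t\mathcal B_s)^{1/2}\|W(s)\|_2\,ds .
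\end{equation}
Here $\mathcal B_t=\sup_x\int b^\sharp dv$. The quantity $\mathcal B_s$ is the same supremum, with the trajectories parametrized by their position and velocity at time $s$. We claim that
\begin{equation}\label{claim}
\mathcal B_t\lesssim\eps(T/S)^2\,T^{-\frac13+C\delta},\qquad \mathcal B_s\lesssim\eps(T/S)^2\,T^{C\delta}.
\end{equation}
The proposition follows from \eqref{Schur} and \eqref{claim} by integration in $\vartheta$. In the proof of the claim, we omit the factors $\eps T^{C\delta}$ in the resulting bounds.

\smallskip\noindent\emph{The term $b_1$.} By (H1), \eqref{Theta} and \eqref{dTheta},
\begin{align*}
b_1^\sharp&\lesssim\nu^{-4}\big(\beta+|\nabla_vV_s-I|+|\nabla_v\Theta|\big)\\
&\lesssim\frac TS\int_s^t\Big\{\nu^{-3}\big[\tau+(t-\sigma)\min(t-\sigma,\sigma-s)\big]\big(|\nabla U|+|\nabla^2U|\big)+\nu^{-4}|U|\Big\}\,d\sigma .
\end{align*}
The term $|U|$ contributes $(T/S)S^{-1/3}$ to both $\mathcal B_t$ and $\mathcal B_s$, by the $L^\infty$ bound. For the other term we use Lemma \ref{lem-av} with the first pair in \eqref{pairs}.

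For $\mathcal B_t$, we take $t_0=t$ and bound the bracket by $T+(t-\sigma)^2$. The contribution is $(T/S)(T\cdot T^{-4/3}+T^{-2/3})$. For $\mathcal B_s$, we take $t_0=s$ and bound the bracket by $2T\jb{\sigma-s}$. The contribution is $(T/S)\,TS^{-1}$.

\smallskip\noindent\emph{The term $b_2$.} By \eqref{flow-bounds} and \eqref{dTheta},
$$b_2^\sharp\lesssim\frac TS\,\nu^2\big[\jb\tau|\nabla_vf|+|\nabla_v^2f|+\tau|\nabla_x\nabla_vf|\big](s,Z_s).$$
We differentiate \eqref{rep-f} at time $s$. We use Lemma \ref{lem-flow} for $Z_{\sigma,s}$, and the inequality $S/\Sigma\le1+s-\sigma$ for $\sigma\le s$. This gives
$$b_2^\sharp\lesssim\frac TS\Big\{\eps_0ST\nu^{-6}\jb{X_0}^{-4}+\nu^{-3}\int_0^s\jb{t-\sigma}\Big[\jb{s-\sigma}\big(|\nabla E|+|\nabla^2E|\big)+S\frac{|E|}\Sigma\Big]d\sigma\Big\}.$$
We apply \eqref{data-disp} and Lemma \ref{lem-av}, with the second and third pairs in \eqref{pairs}.

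For $\mathcal B_t$, we take $t_0=t$ and use $\jb{s-\sigma}\le\jb{t-\sigma}$. The three terms in braces contribute
$$ST^{-2}+T^{-1}+ST^{-5/3}\lesssim T^{-2/3}.$$
For $\mathcal B_s$, we take $t_0=s$ and use $\jb{t-\sigma}\le T$. They contribute
$$TS^{-2}+TS^{-13/9}+TS^{-4/3}\lesssim T/S .$$
This proves \eqref{claim}.
\end{proof}

\subsection{High frequencies}
By Lemma \ref{lem-conv}, the mollified field $U^\flat=P_{\le K_0}U$ is $O(\eps)$-admissible, uniformly in $K_0\ge1$.

\begin{lemma}\label{lem-smooth}
For $\deg\psi\le1$, we have $\|\nabla^{N_0}\cM_\psi[U^\flat](t)\|_2\lesssim\eps K_0^{N_0}$.
\end{lemma}

\begin{proof}
In this proof all quantities refer to $U^\flat$. By Lemma \ref{lem-conv}, $K_0^{1-j}\nabla^jU^\flat$ obeys the bounds \eqref{adm} for the gradient, up to a constant, for $1\le j\le N_0$. The proof of Lemma \ref{lem-line} then gives
$$\int_0^\infty(\Sigma\fa_j+|\nabla^jB|)\,d\sigma\lesssim\eps K_0^{j-1}.$$
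We show by induction that $|\nabla_x^nX_s|+S|\nabla_x^nV_s|\lesssim K_0^{n-1}$ for $1\le n\le N_0$. The case $n=1$ is in \eqref{flow-bounds}. For $n\ge2$, $\nabla_x^nX$ solves \eqref{Jacobi} with zero data at time $t$. Its source is bounded by a sum of terms
$$\fa_j\prod_{i=1}^j|\nabla_x^{n_i}X|\quad(j\ge2),\qquad |\nabla^jB|\,|\nabla_x^{n_0}V|\prod_{i=1}^j|\nabla_x^{n_i}X|\quad(j\ge1),$$
where the $n_i$ are positive and sum to $n$. By the induction hypothesis, $\int\Sigma|h|\,d\sigma\lesssim K_0^{n-1}$. The claim follows from \eqref{Duhamel}.

Differentiating \eqref{rep-f}, we now get
$$|\nabla_x^{N_0}f|\lesssim K_0^{N_0}\Big(\eps_0\nu^{-8}\jb{X_0}^{-4}+\nu^{-5}\sum_{j\le N_0}K_0^{-j}\int_0^t|\nabla^jE|(s,X_s)\,ds\Big),$$
and a similar bound for $f^{lin}$. The Cauchy-Schwarz inequality and the preservation of measure give $\|\int\nu^{-4}|g(X_s)|\,dv\|_2\lesssim\|g\|_2$. We conclude by Bernstein's inequality, since $\int_0^\infty\|E\|_2\,ds\lesssim\eps$ by \eqref{Lq}.
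\end{proof}

\begin{proposition}\label{prop-high}
Assume in addition that $\|U(t)\|_{H^N}\le\eps T^2$ for all $t$. Then $(\varrho,J)[U]$ satisfies \eqref{S2} with $\eps_1=O\big(\eps^{1/2}(\eps_0+\eps^2)^{1/2}\big)$.
\end{proposition}

\begin{proof}
Given $K\ge1$, we choose $K_0=K^{1-\eta}$ with $\eta=\frac1{20(N+1)}$. Proposition \ref{prop-decay} and Lemma \ref{lem-smooth} give
$$\|P_K\cM_\psi[U^\flat]\|_2\lesssim\min\big(\eps_0+\eps^2,\ \eps K^{-\eta N_0}\big)\le\eps^{1/2}(\eps_0+\eps^2)^{1/2}K^{-N-1},$$
because $\eta N_0=2(N+1)$. The difference $W=U-U^\flat$ satisfies $\|W(s)\|_2\lesssim\eps K_0^{-N}S^2$. By Proposition \ref{prop-gain},
$$\|\cM_\psi[U]-\cM_\psi[U^\flat]\|_2\lesssim\eps^2\log(2KT)\,K^{-N-1+\frac1{20}}\,T^{2-\frac17}\lesssim\eps^2K^{-N-\frac{15}{16}}T^{\frac{15}8}.$$
The two bounds together give \eqref{S2}.
\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

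\subsection{Existence and uniqueness}
Let $\eps=C_*\eps_0$, where $C_*\ge1$ is to be chosen. Let $\mathcal K$ be the set of $\eps$-admissible fields such that $\|U(t)\|_{H^N}\le\eps T^2$ for all $t\geq0$. For $U\in\mathcal K$, let $\Phi(U)$ be the solution of \eqref{forced} with the source $J[U]$.

By Propositions \ref{prop-decay}, \ref{prop-high} and \ref{prop-lin}, $\Phi(U)$ satisfies the inequalities that define $\mathcal K$, with $\eps$ replaced by
$$C_1\eps^{1/2}(\eps_0+\eps^2)^{1/2}=C_1\eps\,(C_*^{-1}+\eps)^{1/2}.$$
The constant $C_1$ depends only on $\mu$ and $\delta$. We take $C_*$ large and then $\eps_*$ small. With this choice, $\Phi(\mathcal K)\subset\mathcal K$.

Now let $U_1\in\mathcal K$, and let $U_2$ be a field in the uniqueness class of Theorem \ref{theo-main}. The difference $f[U_2]-f[U_1]$ is transported by the flow of $U_2$, with the source
$$-(E_2-E_1)\cdot\nabla\mu-\big(E_2-E_1+v\times(B_2-B_1)\big)\cdot\nabla_vf[U_1].$$
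By \eqref{crude-f}, this source is at most $C(t)\nu^{-5}|U_2-U_1|$. The flow of $U_2$ preserves measure, and it changes $|v|$ by at most $\int_0^t\|E_2\|_\infty ds$. As in Lemma \ref{lem-smooth}, we deduce that
$$\|J[U_2](t)-J[U_1](t)\|_2\le C(t)\int_0^t\|U_2-U_1\|_2\,ds .$$
The energy estimate for \eqref{forced} and Gr\"onwall's lemma give the same bound for $\|\Phi(U_2)(t)-\Phi(U_1)(t)\|_2$.

Consequently, the iterates $\Phi^n(0)$ converge in $L^2$, uniformly on bounded time intervals. By interpolation, they also converge in $H^4$. The limit $U$ belongs to $\mathcal K$ and satisfies $\Phi(U)=U$. Thus $(f[U],U)$ is a global classical solution of \eqref{VM}. The same inequality proves uniqueness. The estimates \eqref{decay} follow from \eqref{adm}, the $L^2$ bound being obtained by interpolation.

\subsection{Scattering}
By \eqref{rep-f} and Lemma \ref{lem-flow},
$$\nu|\nabla_vf|\lesssim\eps_0T\nu^{-7}\jb{X_0}^{-4}+\nu^{-4}\int_0^t\Big[\tau|\nabla E|+\frac TS|E|\Big](s,X_s)\,ds .$$
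We have $\|\nu^{-4}g(X_s)\|_{L^2_v}\lesssim\min(\|g\|_\infty,\tau^{-3/2}\|g\|_2)$. With \eqref{Lq}, this gives
$$\|\nu\nabla_vf\|_{L^\infty_xL^2_v}\lesssim\eps T^{-\frac12}+\int_0^t\Big[\tau^{-\frac12}\|\nabla E\|_2+\frac TS\min\big(\|E\|_\infty,\tau^{-\frac32}\|E\|_2\big)\Big]ds\lesssim\eps T^{-\frac12}.$$
The Vlasov equation then yields
$$\big\|\partial_t[f(t,x+tv,v)]\big\|_{L^2_{x,v}}\lesssim\|E\|_2+\|U\|_2\,\|\nu\nabla_vf\|_{L^\infty_xL^2_v}\lesssim\eps T^{-\frac{11}9+C\delta}.$$
Since $2/9>1/5$, integration in time proves \eqref{scat}. This ends the proof of Theorem \ref{theo-main}. \qed

\appendix

\section{Two elementary lemmas}

\begin{lemma}\label{lem-Cauchy}
Let $g$ be even, with $\int g=1$ and $|g^{(j)}(u)|\lesssim\jb u^{-2-j}$ for all $j$. Then $m(\zeta)=\zeta\int g(u)(\zeta+u-i0)^{-1}du$ is smooth on $\RR$, and $|\partial_\zeta^j(m-1)|\lesssim\jb\zeta^{-1-j}$.
\end{lemma}

\begin{proof}
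We have $m-1=-\int ug(u)(\zeta+u-i0)^{-1}du$. The Cauchy transform is bounded on every $H^j(\RR)$, which settles the case of bounded $\zeta$.

For $\Lambda\le|\zeta|\le2\Lambda$ with $\Lambda\ge1$, we split the integral with the cutoff $\chi(4u/\Lambda)$. By parity, the inner part equals
$$\int\frac{u^2g(u)\chi(4u/\Lambda)}{\zeta^2-u^2}\,du,$$
and its $j$-th derivative is $O(\Lambda^{-1-j})$. After rescaling $u$ and $\zeta$ by $\Lambda$, the outer part is $\Lambda^{-1}$ times the Cauchy transform of $\Lambda^2ug(\Lambda u)(1-\chi(4u))$. This function is bounded in every $H^j(\RR)$, uniformly in $\Lambda$.
\end{proof}

\begin{lemma}\label{lem-conv}
Convolution with $K^3\jb{Kx}^{-4}$ is bounded on $L^q$ for $1\le q\le\infty$, and on $L^\infty_b$ for $0\le b<3$, uniformly in $K>0$. If $|g|\le\jb x^{-3}$ and $|\nabla g|\le\jb x^{-4}$, then $\|P_Kg\|_1\lesssim\log(2+1/K)$.
\end{lemma}

\begin{proof}
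The bound on $L^q$ is Young's inequality. The convolution is dominated by the Hardy-Littlewood maximal function, and the maximal function of $\jb x^{-b}$ is $O(\jb x^{-b})$. This gives the weighted bound.

For the last claim, we may assume that $K\le1$. Then $\|\chi(Kx)g\|_1\lesssim\log(2/K)$, while
$$\|P_K[(1-\chi(Kx))g]\|_1\lesssim K^{-1}\|\nabla[(1-\chi(Kx))g]\|_1\lesssim1.\qedhere$$
\end{proof}

\end{document}
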